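# On the distribution of polynomials in sums of residues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Littlewood–Offord problem for hypersurfaces over an arbitrary field. Given that $a_1,\dots,a_n\in K^k$ include $b$ disjoint bases, we find the exact maximum number of the $2^n$ sums $\sum\varepsilon_ia_i$, $\varepsilon_i\in\{0,1\}$, that can lie on a hypersurface of degree $d$. We also prove the polynomial Littlewood–Offord conjecture of Nguyen and Vu in every characteristic $p$: a multilinear polynomial of degree $d$ with $mn^{d-1}$ nonzero terms of degree $d$ vanishes on a proportion $O_d(1/p+1/\sqrt m)$ of the cube.

## 1. Introduction

Griggs [8], answering a question of Vaughan and Wooley [18], found the largest number of the $2^n$ sums $\sum_{i=1}^n\varepsilon_ia_i$, with $\varepsilon_i\in\{0,1\}$, that can fall into $d$ prescribed classes mod $q$ when the $a_i$ are units. For a prime modulus, a set of $d$ classes is the zero set of a polynomial of degree $d$. So one may ask the same question for vectors $a_i$ and a polynomial in several variables or, more broadly, for any polynomial in the $\varepsilon_i$.

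Throughout, $K$ is a field of characteristic $p$. In characteristic zero we put $p=\infty$, so that $1/p=0$ and congruence mod $p$ means equality. Following [8], write
$$
\binom bs_p=\sum_{j\equiv s\ (\mathrm{mod}\ p)}\binom bj,\qquad 
S(b,d)=\sum_{(b-d)/2\le s<(b+d)/2}\binom bs_p\quad(0\le d\le p),
$$
and let $S(b,d)=2^b$ for $d>p$. For $b\ge1$ we have
$$
S(b,d)\le 2^b\,d\left(\frac1p+\frac1{\sqrt b}\right).\tag{1}
$$
(Each superlevel set of $j\mapsto\binom bj$ is an interval, and an interval of $L$ integers meets a residue class at most $L/p+1$ times. Hence $\binom bs_p\le 2^b/p+\binom b{\lfloor b/2\rfloor}$.)

For vectors in $K^k$, the usual replacement for the condition $a_i\ne0$ is that the sequence $a_1,\dots,a_n$ include $b$ disjoint bases of $K^k$. Take $b$ copies of the standard basis together with $n-kb$ zero vectors, and let $f(t)=\prod_s(t_1-s)$, where $s$ runs over the $\min(d,p)$ middle values. Then $f$ vanishes at exactly $2^{n-b}S(b,d)$ of the sums. We shall prove that no choice of bases and polynomial does better.

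These questions descend from a lemma of Littlewood and Offord [12], whose sharp form is due to Erdős [4]. Over $\mathbf C$ they have been studied extensively. Halász [9] treated sums of vectors lying in an affine subspace. Kwan and Sauermann [11] conjectured that, given $b$ disjoint bases, a variety of codimension $c$ and degree $d$ contains a proportion $O_{d,k}(b^{-c/2})$ of the sums. Grebennikov and Kwan [6] proved this using inverse theorems and lattice point counts.

The study of general polynomials was advanced by Costello, Tao and Vu [1]. Nguyen and Vu conjectured (see [13]) that a multilinear polynomial of degree $d$ with $mn^{d-1}$ nonzero terms of degree $d$ vanishes on a proportion $O_d(1/\sqrt m)$ of the cube. Meka, Nguyen and Vu [13] came within a polylogarithmic factor, and Kwan and Sauermann [11] settled $d=2$. The conjecture over $\mathbf C$ was proved in 2026 by an argument found by GPT-6 Pro and presented by Grebennikov [5]. It also follows from the proof of the Gotsman–Linial conjecture in [15]. These two arguments rest on positivity over the reals and do not apply mod $p$, where the answer must acquire a term of order $1/p$.

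Our approach is algebraic and treats all fields alike. We bound the number of zeros by the number of Jordan blocks of a nilpotent operator, and follow the blocks as variables are added one at a time. Theorem 1 gives the exact answer for hypersurfaces, and appears to be new even over $\mathbf R$. Theorem 2 proves the Nguyen–Vu conjecture in every characteristic. In Section 3 we obtain the Kwan–Sauermann bound for varieties over every field, with an explicit constant independent of $k$.

## 2. The main results

Enlarging $K$ changes none of our counts, so in the proofs we take $K$ to be algebraically closed.

**Theorem 1.** *Suppose that $a_1,\dots,a_n\in K^k$ include $b$ disjoint bases of $K^k$. Let $f$ be a nonzero polynomial on $K^k$ of degree at most $d$. Then $f$ vanishes at no more than*
$$2^{n-b}S(b,d)$$
*of the $2^n$ sums $\sum\varepsilon_ia_i$. This bound is attained for all $k$, $b$, $d$ and $n\ge kb$.*

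*Proof.* The example in Section 1 attains the bound. For the upper bound we need three lemmas.

For a finite set $V$, let $A_V=K[x_i:i\in V]/(x_i^2:i\in V)$. This graded algebra has the $2^{|V|}$ square-free monomials as a basis. We identify an element of $A_V$ with the operator of multiplication by it.

**Lemma 1.** *Let $F_1,\dots,F_c\in K[x_1,\dots,x_n]$, with $\deg F_\nu\le d_\nu$. Let $\varphi_\nu$ be the image in $A=A_{[n]}$ of the part of $F_\nu$ of degree $d_\nu$. Then the $F_\nu$ have at most $\dim A/(\varphi_1,\dots,\varphi_c)$ common zeros in $\{0,1\}^n$.*

The square-free monomials also form a basis of the algebra of functions on $\{0,1\}^n$. In that algebra, the codimension of the ideal generated by the $F_\nu$ is the number of common zeros.

The ideal $(\varphi_1,\dots,\varphi_c)$ of $A$ has a basis of homogeneous elements. Write such an element, of degree $j$, as $\sum\varphi_\nu u_\nu$, with $u_\nu$ square-free and homogeneous of degree $j-d_\nu$. Replacing $x_i^2$ by $x_i$ lowers degree. So the function $\sum F_\nu u_\nu$, expanded in square-free monomials, has top-degree part $\sum\varphi_\nu u_\nu$. The functions obtained in this way are therefore linearly independent, which proves Lemma 1.

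The next lemma describes the effect of adding one variable.

**Lemma 2.** *Let $g$ and $h$ be commuting operators on a finite-dimensional space $M$. Suppose that $g$ is nilpotent, with $m_j$ Jordan blocks of size $j$. Let $T=g+xh$ act on $M\oplus xM$, where $x^2=0$. Then there are integers $0\le r_j\le m_j$ such that*

(a) $\dim\ker T^j\le 2\dim\ker g^j-r_j$ *for* $1\le j<p$;

(b) $\sum_j(m_j-r_j)\le 2\dim\ker h$.

Choose a Jordan basis $\{g^se:0\le s<\lambda(e)\}$, where $e$ runs over the generators of the blocks and $\lambda(e)$ is the size of the block. Give $g^se$ the *weight* $\lambda(e)-1-2s$.

Suppose that $\lambda(e)=j$. Since $g^jhe=0$, the vector $he$ is a combination of basis vectors $g^se'$ with $s\ge\lambda(e')-j$. Such a vector has weight at most $j-1-|\lambda(e')-j|$. Its weight is therefore less than $j-1$ unless $s=0$ and $\lambda(e')=j$. The coefficients of these exceptional vectors form an $m_j\times m_j$ matrix $H_j$. We let $r_j$ be its rank.

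For (a), we compute
$$T^j(u+xw)=g^ju+x\,(g^jw+jg^{j-1}hu).$$
As $j\neq0$ in $K$, a vector in the kernel has $u\in\ker g^j$ and $g^{j-1}hu\in g^jM$. Given $u$, the vector $w$ is determined up to $\ker g^j$. Now consider the map $u\mapsto g^{j-1}hu$ from $\ker g^j$ to $M/g^jM$. It sends the generators of size $j$ to combinations of the independent vectors $g^{j-1}e'$ with $\lambda(e')=j$, and the matrix of coefficients is $H_j$. So this map has rank at least $r_j$, and (a) follows.

For (b), let $W_w$ be the span of the basis vectors of weight at most $w$. Since $hg^se=g^she$, each $W_w$ is invariant under $h$. Moreover, $h$ acts on $W_0/W_{-1}$ as the direct sum of the $H_j$ with $j$ odd, and on $W_1/W_0$ as the direct sum of the $H_j$ with $j$ even. The nullity of an operator does not increase on passing to an invariant subspace (look at kernels) or to a quotient (look at cokernels). Hence the odd terms and the even terms in (b) each sum to at most $\dim\ker h$. This proves Lemma 2.

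As a first application, let $N(b,j)$ be the nullity of $(x_1+\dots+x_b)^j$ on $A_{[b]}$. Apply Lemma 2 with $g=x_1+\dots+x_b$ and $h=1$. By (b),
$$r_j=m_j=2N(b,j)-N(b,j-1)-N(b,j+1).$$
So (a) gives
$$N(b+1,j)\le N(b,j-1)+N(b,j+1)\qquad(1\le j<p).$$
By Pascal's rule, $S$ satisfies this recurrence with equality. Also $N\le S$ when $b=0$, when $j=0$, and when $j\ge p$. Induction on $b$ yields
$$
\dim\ker(x_1+\dots+x_b)^j\le S(b,j)\quad\text{on }A_{[b]}.\tag{2}
$$

The third lemma lets us replace a whole basis by a single vector of our choice. For $v_1,\dots,v_b\in K^k$, let $E(v_1,\dots,v_b)$ be the space $A_{[b]}$, made into a module over $R=K[t_1,\dots,t_k]$ by letting $t=(t_1,\dots,t_k)$ act as $\sum v_jx_j$. Thus
$$E(v_1,\dots,v_b)=E(v_1)\otimes_K\dots\otimes_KE(v_b),$$
where $t$ acts on a tensor product as $t\otimes1+1\otimes t$. Fix an ideal $I$ of $R$, and put $\ell(M)=\dim M/IM$.

**Lemma 3.** *If $a_1,\dots,a_{kb}$ is a union of $b$ bases of $K^k$, then for every choice of $v_1,\dots,v_b\in K^k$,*
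$$\ell\bigl(E(a_1,\dots,a_{kb})\bigr)\le 2^{kb-b}\,\ell\bigl(E(v_1,\dots,v_b)\bigr).$$

For $u,w\in K^k$ and $c\in K$, there is an exact sequence of $R$-modules
$$
0\longrightarrow E(u-cw)\longrightarrow E(u,w)\longrightarrow E(u+cw)\longrightarrow0.\tag{3}
$$
The surjection is $x_1\mapsto x_1$, $x_2\mapsto cx_1$. Its kernel is spanned by $x_2-cx_1$ and $x_1x_2$, and
$$(ux_1+wx_2)(x_2-cx_1)=(u-cw)x_1x_2.$$

Let $u_{j1},\dots,u_{jk}$ be the $j$th basis, and choose nonzero scalars $c_{j1},\dots,c_{jk}$ for each $j$. Note that $E(u_{j1})\cong E(c_{j1}u_{j1})$, and that tensoring over $K$ is exact. Repeated use of (3) therefore gives a filtration of $E(a_1,\dots,a_{kb})$ with $2^{kb-b}$ factors $E(w_1,\dots,w_b)$, where
$$
w_j=c_{j1}u_{j1}\pm c_{j2}u_{j2}\pm\dots\pm c_{jk}u_{jk}.
$$
There is one factor for each pattern of signs. Since $M\mapsto M/IM$ is right exact, $\ell$ of the whole module is at most the sum of $\ell$ over the factors.

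Now $\ell(E(w_1,\dots,w_b))$ is the dimension of the cokernel of a matrix whose entries are polynomials in the $w_j$. It therefore takes its minimum value on a nonempty Zariski-open subset $\Omega$ of $K^{kb}$. For each pattern of signs, the map $(c_{ji})\mapsto(w_1,\dots,w_b)$ is a linear automorphism of $K^{kb}$. Finitely many nonempty open sets have a common point, so we can choose nonzero $c_{ji}$ for which every pattern lands in $\Omega$. Then every factor has the minimum value of $\ell$, which is at most $\ell(E(v_1,\dots,v_b))$. This proves Lemma 3.

We can now finish the proof. Fix the $\varepsilon_i$ outside the $b$ bases. This translates $f$ without changing its leading form $\bar f$, so we may assume that $n=kb$. Let $e=\deg f\le d$, take $I=(\bar f)$, and choose $v\in K^k$ with $\bar f(v)\ne0$. On $E(v,\dots,v)$ the form $\bar f$ acts as $\bar f(v)(x_1+\dots+x_b)^e$. By Lemma 1, Lemma 3 and (2), the number of zeros is at most
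$$
\ell\bigl(E(a_1,\dots,a_n)\bigr)\le2^{n-b}\,\ell\bigl(E(v,\dots,v)\bigr)\le 2^{n-b}S(b,e)\le2^{n-b}S(b,d).\qquad\square
$$

Taking $k=1$ and $b=n$ recovers the theorem of [8] for prime moduli. We turn to arbitrary polynomials in the $\varepsilon_i$, where the operator $h$ of Lemma 2 will be a partial derivative.

**Theorem 2.** *Let $F\in K[x_1,\dots,x_n]$ be multilinear of degree $d\ge1$, with at least $m\binom n{d-1}$ nonzero coefficients of degree $d$. Then the proportion of points of $\{0,1\}^n$ at which $F$ vanishes is at most*
$$
(2^d-1)\left(\frac1p+4\sqrt{\frac dm}\right).
$$

*Proof.* We may assume that $m\ge d$, since otherwise the bound exceeds $1$. Put
$$b=\lfloor m/d\rfloor,\qquad \gamma=\frac1p+\sqrt{\frac8b}.$$
As $b\ge m/(2d)$, we have $\gamma\le 1/p+4\sqrt{d/m}$.

Call a family of $e$-sets *thick* if it is nonempty and every $(e-1)$-set that lies in one of its members lies in at least $eb$ of them. (For $e=0$, the family $\{\emptyset\}$ is thick.) We identify square-free monomials with sets.

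The degree $d$ monomials of $F$ include a thick family. To find one, repeatedly pick a $(d-1)$-set that lies in at least one but fewer than $db$ of the remaining monomials, and delete those monomials. No set is picked twice, so fewer than $m\binom n{d-1}$ monomials are deleted, and some survive.

For $\varphi\in A_V$, write $\kappa(\varphi)=2^{-|V|}\dim\ker\varphi$. By Lemma 1, it suffices to prove the following claim.

*If $\varphi\in A_V$ is homogeneous of degree $e$ and its monomials include a thick family $\mathcal H$, then $\kappa(\varphi)\le(2^e-1)\gamma$.*

We use induction on $e$. For $e=0$, the element $\varphi$ is a nonzero constant, so $\kappa(\varphi)=0$.

Let $e\ge1$. The members of $\mathcal H$ cover at least $b$ elements of $V$. Label $b$ of these elements $1,\dots,b$, and put $Y=V\setminus[b]$. For each $i\in[b]$, we claim that
$$\mathcal H_i=\{B\subseteq Y:B\cup\{i\}\in\mathcal H\}$$
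is a thick family of $(e-1)$-sets. This is clear for $e=1$. For $e\ge2$, any $(e-1)$-subset of a member of $\mathcal H$ can be completed to a member in at least $eb$ ways, and at least $(e-1)b$ of these use an element of $Y$. Starting from a member containing $i$, we can therefore exchange its other elements of $[b]$, one at a time, for elements of $Y$. So $\mathcal H_i$ is nonempty. The same count shows that it is thick.

For $0\le i\le b$, let $\varphi_i\in A_{Y\cup[i]}$ be obtained from $\varphi$ by setting $x_{i+1}=\dots=x_b=0$. Each $\varphi_i$ is nilpotent, and
$$\varphi_i=\varphi_{i-1}+x_ih_i,$$
where $h_i\in A_{Y\cup[i-1]}$ is homogeneous of degree $e-1$. The monomials of $h_i$ include $\mathcal H_i$, so by induction
$$\kappa(h_i)\le\kappa':=(2^{e-1}-1)\gamma.$$

Set
$$J=\min\bigl(p-1,\lfloor\sqrt{b/2}\rfloor\bigr),\qquad \Phi_i=\sum_{j=1}^J\kappa(\varphi_i^j),$$
so that $0\le\Phi_i\le J$. Apply Lemma 2 with $M=A_{Y\cup[i-1]}$, $g=\varphi_{i-1}$ and $h=h_i$. Part (a) with $j=1$ shows that $\kappa(\varphi_i)$ is nonincreasing in $i$. Hence $g$ has at least $\kappa(\varphi)\dim M$ Jordan blocks. At most $\dim M/(J+1)$ of them have size greater than $J$. Parts (a) and (b) now give
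$$
\Phi_{i-1}-\Phi_i\ \ge\ \frac{\sum_{j\le J}r_j}{2\dim M}\ \ge\ \frac{\sum_{j\le J}m_j-2\dim\ker h_i}{2\dim M}\ \ge\ \frac12\left(\kappa(\varphi)-\frac1{J+1}-2\kappa'\right).
$$
Summing over $i=1,\dots,b$, we obtain
$$
\kappa(\varphi)\le2\kappa'+\frac1{J+1}+\frac{2J}b\le2\kappa'+\frac1p+2\sqrt{\frac2b}=(2^e-1)\gamma.\qquad\square
$$

For fixed $d$, both terms in Theorem 2 have the right order. Take $n\ge2d$ and $s\le n/2$, and multiply $x_1+\dots+x_s-\lfloor s/2\rfloor$ by the elementary symmetric polynomial of degree $d-1$ in the remaining variables. The product has $\Omega_d(sn^{d-1})$ terms of degree $d$. It vanishes on a proportion at least $2^{-s}S(s,1)=\Omega(1/p+1/\sqrt s)$ of the cube.

## 3. Related remarks

The model for Lemma 2 is the inductive partition of Kleitman [10] and its mod $q$ version in [8]. There a class of size $\lambda<q$ gives rise to classes of sizes $\lambda+1$ and $\lambda-1$, while a class of size $q$ is duplicated. For prime $q$, this is also the classical rule for tensoring a Jordan block with a block of size two [7]. The partition argument needs a new variable to act by translation, which is the case $h=1$. Part (b) of Lemma 2 shows that it is enough for $h$ to have a small kernel.

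The weights in that lemma are those of the monodromy filtration [2]. Raising operators were applied to subset sums by Stanley [17], and dimension counts of the kind in Lemma 1 are familiar from the work of Smolensky [16].

Since Lemma 3 holds for every ideal, it also applies to systems of equations.

**Theorem 3.** *Let $f_1,\dots,f_c$ be polynomials on $K^k$ of positive degrees $d_1,\dots,d_c$. Suppose that the common zero set of their leading forms, over the algebraic closure, has codimension $c$. If $a_1,\dots,a_n$ include $b_1+\dots+b_c$ disjoint bases, then the proportion of the sums at which all the $f_\nu$ vanish is at most*
$$\prod_{\nu=1}^c2^{-b_\nu}S(b_\nu,d_\nu).$$

*Proof.* Let $I$ be generated by the leading forms $\bar f_\nu$. For every $Q\subseteq[c]$, the forms $\bar f_\nu$ with $\nu\in Q$ define a cone of codimension $|Q|$. So we can choose independent vectors $v_1,\dots,v_c$, in general position, such that for each $Q$ this cone meets $\operatorname{span}\{v_\nu:\nu\in Q\}$ only at $0$.

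Let $E$ be the module formed from $b_\nu$ copies of each $v_\nu$. After fixing the $\varepsilon_i$ outside the bases, Lemmas 1 and 3 bound the proportion by $\ell(E)/\dim E$.

Write $E=\bigotimes_\nu A_{[b_\nu]}$, and let $s_\nu$ be the sum of the variables in the $\nu$th factor. Then $t$ acts as $\sum v_\nu s_\nu$. Splitting each factor into Jordan blocks for $s_\nu$ expresses $E$ as a direct sum of modules
$$K[s_1,\dots,s_c]/(s_1^{\lambda_1},\dots,s_c^{\lambda_c}).$$

For one such summand, put $Q=\{\nu:\lambda_\nu\ge d_\nu\}$. Consider the $c$ forms $\bar f_\nu(\sum_\mu v_\mu s_\mu)$ for $\nu\in Q$ and $s_\nu^{\lambda_\nu}$ for $\nu\notin Q$. Their only common zero is $0$, so by Bézout's theorem they generate an ideal of codimension $\prod_\nu\min(\lambda_\nu,d_\nu)$. This number bounds $\ell$ of the summand. Adding over the summands and using (2), we get
$$\ell(E)\le\prod_\nu\dim\ker s_\nu^{d_\nu}\le\prod_\nu S(b_\nu,d_\nu).\qquad\square$$

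This yields the bound conjectured in [11], and proved over $\mathbf C$ in [6], for every field and with no dependence on the ambient dimension.

**Corollary 1.** *Let $X\subseteq\overline K^{\,k}$ be a variety whose components have codimension at least $c\ge1$ and whose degrees sum to at most $d$. If $a_1,\dots,a_n$ include $b\ge c$ disjoint bases, then the proportion of the sums lying in $X$ is at most*
$$
d^{\,c}\left(\frac1p+\sqrt{\frac{2c}b}\right)^{c}.
$$

*Proof.* Since $\sum d_i^c\le(\sum d_i)^c$, we may assume that $X$ is irreducible of degree $d$. An irreducible projective variety of degree $d$ is the common zero set of forms of degree $d$ [14, Theorem 1]. Apply this to the projective closure of $X$. The restrictions of these forms to the hyperplane at infinity define a cone in $\overline K^{\,k}$ of dimension $\dim X$. So $c$ general linear combinations of the forms, dehomogenized, vanish on $X$ and satisfy the hypothesis of Theorem 3. Take each $b_\nu=\lfloor b/c\rfloor\ge b/(2c)$ and use (1). $\square$

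If the target contains no line, we need only assume, as in the original problem, that the vectors are nonzero.

**Corollary 2.** *Let $X\subseteq\overline K^{\,k}$ be defined by polynomials of degree at most $d$, and suppose that $X$ contains no line. Let $a_1,\dots,a_n$ be nonzero, and put $b=\lfloor n/k\rfloor$. Then at most $2^{n-b}S(b,d)$ of the sums lie in $X$.*

*Proof.* Choose a nonzero subspace $L$ maximizing $|\{i:a_i\in L\}|/\dim L$. This ratio is at least $b$. By maximality, each subspace $L'\subseteq L$ misses at least $b(\dim L-\dim L')$ of the $a_i$ in $L$. By Edmonds's base packing theorem [3], this condition implies that those $a_i$ include $b$ disjoint bases of $L$.

Fix the $\varepsilon_i$ for which $a_i\notin L$. The remaining sums lie in a coset of $L$. That coset is not contained in $X$, so one of the defining polynomials is nonzero on it, and Theorem 1 applies. $\square$

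All these bounds remain valid if each $\varepsilon_i$ ranges over its own pair of distinct elements of $K$, since an affine substitution preserves the hypotheses. In particular, they hold for signs $\pm1$ when $p\ne2$.

Two refinements of Theorem 2 are not proved here. Over $\mathbf C$, the argument in [5] needs only that $F$ have $m$ pairwise disjoint monomials of degree $d$, and we have not obtained the optimal bound under that weaker hypothesis in positive characteristic. Also, Theorem 1 suggests that the coefficient $2^d-1$ of $1/p$ should be $d$.
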